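\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\D}{{\mathcal D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Tacnodes and cusps of symplectic curves]
{How many tacnodes and cusps can a symplectic plane curve have?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the largest number of tacnodes on a symplectic curve of degree $d$ in $\CP^2$ is $(\frac29+o(1))d^2$. We also show that such a curve has at most $\frac5{16}(d+2)^2$ cusps. Both upper bounds come from one inequality for curves with simple singularities. It extends the Hirzebruch--Miyaoka inequality to the symplectic category up to a linear term, and its leading coefficient is optimal. The main technical result is the orbifold Bogomolov--Miyaoka--Yau inequality for symplectic $4$-orbifolds with rational double points and $b_2^+>1$ which have a Morse function without critical points of index one. Its proof uses a gauge theory with structure group $PU(2,1)$.
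\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical problem, associated with Zariski in the case of cusps, asks how many singular points of a given type can lie on a plane curve of degree $d$ (see \cite{GSh} for a survey). For nodes the genus formula gives the answer. For the next two singularities, the cusp $y^2=x^3$ and the tacnode $y^2=x^4$, even the leading term in $d$ is unknown. The strongest upper bounds all rest on the Bogomolov--Miyaoka--Yau (BMY) inequality. From Miyaoka's orbifold version of it \cite{Mi}, Hirzebruch \cite{H} obtained $\frac5{16}d^2$ for cusps and $\frac29d^2$ for tacnodes, and Langer \cite{L} lowered the first coefficient to $(125+\sqrt{73})/432$.

In this paper we study the problem for symplectic curves. By a {\bf symplectic curve} we mean a compact subset of $(\CP^2,\omega_{FS})$ which is an embedded symplectic surface away from finitely many points, and which near each of these points is a reduced complex curve for some complex structure tamed by $\omega_{FS}$ (cf. \cite{GoS}). Many such curves are not isotopic to algebraic ones \cite{Mo}. The bounds that come from semicontinuity of the spectrum \cite{V} have topological proofs by means of signatures (cf. \cite{BN}), and they give the coefficients $\frac{23}{72}$ for cusps and $\frac{11}{48}$ for tacnodes. To our knowledge it has been open whether Hirzebruch's bounds persist, the obstacle being that the BMY inequality is only a conjecture for symplectic $4$-manifolds.

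Our first theorem settles the asymptotic problem for tacnodes.

\begin{theorem}\label{main}
Let $t(d)$ be the largest number of tacnodes on a symplectic curve of degree $d$ in $\CP^2$ with only simple singularities. Then
$$\lim_{d\to\infty}\frac{t(d)}{d^2}=\frac29 .$$
The limit is the same if no singularities other than tacnodes are allowed.
\end{theorem}

Recall that a curve singularity $h(x,y)=0$ at a point $p$ is simple if the surface $z^2=h(x,y)$ is locally isomorphic to $\C^2/\Gamma_p$ for a finite group $\Gamma_p\subset SU(2)$. Let $\mu_p$ be the Milnor number and put
$$m(p)=\mu_p+1-\frac1{|\Gamma_p|}.$$
This equals $\frac32$, $\frac83$ and $\frac{15}4$ for a node, a cusp and a tacnode respectively.

\begin{theorem}\label{upper}
For a symplectic curve of degree $d$ in $\CP^2$ with only simple singularities,
$$\sum_p m(p)\le \frac56(d+2)^2 .$$
In particular, the curve has at most $\frac5{16}(d+2)^2$ cusps and at most $\frac29(d+2)^2$ tacnodes.
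\end{theorem}

\begin{remark}
By Theorem \ref{main}, the coefficient $\frac56$ cannot be lowered. Theorem \ref{upper} falls short of the algebraic results in two respects. Its linear term is worse than in Hirzebruch's bound $\frac56d^2-d$ for even $d\geq 6$, and it does not reach Langer's coefficient for cusps. We do not determine the optimal coefficient for cusps. We also do not claim that the curves constructed for Theorem \ref{main} are isotopic to algebraic curves.
\end{remark}

Theorem \ref{upper} is deduced from the following case of the symplectic orbifold BMY inequality. A function on an orbifold is called Morse if it lifts to a Morse function in every uniformizing chart, and indices are computed in the charts.

\begin{theorem}\label{bmy}
Let $(X,\omega)$ be a closed connected symplectic $4$-orbifold with $b_2^+\ge2$ and with finitely many singular points, whose local groups lie in $SU(2)$. If $X$ has a Morse function with no critical point of index $1$, then its orbifold Chern numbers satisfy $c_1^2\le 3c_2$.
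\end{theorem}

\begin{remark}
(1) The conjectural inequality for symplectic orbifolds is discussed by Jo and Park \cite{JP}, who prove it when the canonical class vanishes rationally. Feehan and Leness \cite{FL} have a program to prove the BMY inequality for smooth manifolds with non-abelian monopoles.

(2) The equations we use are a real form of those of Kapustin and Witten \cite{KW}. They are modeled on the Higgs bundle of rank three by which Simpson \cite{Si} proves the BMY inequality. We produce a solution by a large perturbation, following Taubes \cite{T}. The Morse function enters through Witten's deformation \cite{W}, combined with a comparison to a scalar Schr\"odinger operator of the kind used by Elworthy and Rosenberg \cite{ER}.
\end{remark}

The paper is organized as follows. Section 2 proves Theorem \ref{bmy}. In Section 3 we associate to a symplectic curve an orbifold satisfying its hypotheses, and deduce Theorem \ref{upper}. In Section 4 we transplant a periodic curve in $\C^2$ to $\CP^2$ by Donaldson's method and complete the proof of Theorem \ref{main}.

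\section{Chern numbers of orbifolds without critical points of index one}

Let $(X,\omega)$ be as in Theorem \ref{bmy} and let $f$ be the Morse function. Fix a compatible almost complex structure $J$ and the associated metric, and put $T=T^{1,0}X$. We assume throughout this section that
$$\epsilon_0:=\tfrac{8\pi^2}3\big(c_1(T)^2-3c_2(T)\big)>0,$$
and we will reach a contradiction.

All bundles are orbifold bundles. A Hermitian bundle $E$ of rank two is {\bf admissible} if $c_1(E)=c_1(T)$ in real cohomology and $c_2(E)\le c_2(T)$. We write $\|\cdot\|$ for the $L^2$-norm. The positive constants $c,C$ may change from line to line, but they never depend on $E$.

\subsection{The equations and an a priori bound}

Give $\mathfrak u(E)$ the positive definite inner product
$$\langle a,b\rangle=-\tr(ab)+\tfrac13\tr a\,\tr b.$$
Let $A$ be a unitary connection on $E$ with curvature $F$, and let $\phi\in\Omega^1(E)$. Define $\mathfrak u(E)$-valued $2$-forms
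$$Q=\phi\wedge\phi^*,\qquad P=Q+(\tr Q)1 .$$
Then $\langle a,P\rangle=-\tr(aQ)$ for $a\in\mathfrak u(E)$. Since $\tr(Q\wedge Q)=-\tr Q\wedge\tr Q$, we have $\langle P\wedge P\rangle=0$, which means that $|P^+|=|P^-|$ pointwise. Chern--Weil theory, and Stokes' theorem applied to $\phi^*\wedge d_A\phi$, give
\begin{equation}\label{stokes}
\int\langle F\wedge F\rangle=\tfrac{8\pi^2}3\big(c_1(E)^2-3c_2(E)\big),\qquad
\int\langle F\wedge P\rangle=\|d_A^+\phi\|^2-\|d_A^-\phi\|^2 .
\end{equation}

The operator $D_A=(\sqrt2\,d_A^-,d_A^*)$ is of Dirac type. Let $\nabla$ be the product of $A$ and the Levi-Civita connection. The Weitzenb\"ock formula reads
\begin{equation}\label{weitz}
\re\langle D_A^*D_A\phi,\phi\rangle=\tfrac12d^*d|\phi|^2+|\nabla\phi|^2+\Ric(\phi,\phi)-2\langle F^+,P^+\rangle .
\end{equation}
For $t\ge0$ let $D_{A,t}\phi=(\sqrt2\,d_A^-\phi,\;e^{2tf}d_A^*(e^{-2tf}\phi))$, which differs from $D_A\phi$ by a term of order zero. Given an imaginary self-dual $2$-form $\eta$, regarded as a scalar endomorphism of $E$, we consider the equations
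\begin{equation}\label{eq}
F^++P^+=\eta,\qquad D_{A,t}\phi=0 .
\end{equation}
The pair $(A,\phi)$ is a $PU(2,1)$-connection, and $F+P$ and $d_A\phi$ are the two components of its curvature. By \eqref{stokes}, a solution satisfies
\begin{equation}\label{energy}
\tfrac{8\pi^2}3\big(c_1(E)^2-3c_2(E)\big)+\|(F+P)^-\|^2+2\|d_A\phi\|^2=\|\eta\|^2 .
\end{equation}
In particular, there is no solution on an admissible bundle when $\|\eta\|^2<\epsilon_0$.

\begin{lemma}\label{witten}
There are $t_0,M_0>0$ such that every solution of \eqref{eq} with $t=t_0$ on an admissible bundle satisfies $\|\phi\|\le M_0\|\eta\|$.
\end{lemma}

\begin{proof}
Put $w=e^{-2tf}$. As $d_A^*(w\phi)=0$, the weighted Bochner formula gives
$$\int w|d_A\phi|^2=\int w\big(|\nabla\phi|^2+(\Ric+2t\nabla^2f)(\phi,\phi)-\langle F,P\rangle\big).$$
We have $-\langle F,P\rangle\ge-\frac14|F+P|^2$. Let $\lambda_1\le\dots\le\lambda_4$ be the eigenvalues of $\nabla^2f$, and let $v=e^{-tf}|\phi|$. Kato's inequality and an integration by parts give
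\begin{equation}\label{kato}
\int|dv|^2+\Big(t^2|df|^2+t\big(2\lambda_1-\textstyle\sum\lambda_i\big)-C\Big)v^2\le\displaystyle\int w\big(|d_A\phi|^2+\tfrac14|F+P|^2\big),
\end{equation}
with $C$ independent of $t$.

At a critical point, $2\lambda_1-\sum\lambda_i+\sum|\lambda_i|$ equals $2\lambda_1>0$ if the index is $0$, and it is at least $2|\lambda_2|>0$ if the index is at least $2$. So there is a $\theta<1$ with $2\lambda_1-\sum\lambda_i+\theta\sum|\lambda_i|>0$ at all critical points. Near each of them, take normal coordinates diagonalizing the Hessian, and cut off the vector field $\theta\sum|\lambda_i|x_i\partial_i$ in a small ball. This gives a vector field $\xi$ on $X$ with $|\xi|\le\theta'|df|$ for some $\theta'<1$.

Expanding $\int|\nabla v+tv\xi|^2\ge0$ shows that $\int|dv|^2\ge\int(t\operatorname{div}\xi-t^2|\xi|^2)v^2$. Hence the left side of \eqref{kato} is at least
$$\int\Big((1-\theta'^2)t^2|df|^2+t\big(2\lambda_1-\textstyle\sum\lambda_i+\operatorname{div}\xi\big)-C\Big)v^2 .$$
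The coefficient of $t$ is positive near the critical points, so this is at least $\|v\|^2$ for a large $t=t_0$. By \eqref{energy}, the right side of \eqref{kato} is bounded by a multiple of $\|\eta\|^2$.
\end{proof}

\subsection{Large perturbations}

For $r>0$ put $\eta_r=-\frac{3i}2r\omega$ and $\zeta=P^+-\eta_r$. Fix $M$ such that $M_0\|\eta_r\|<Mr$. In this subsection the constants are independent of $r$.

Write $\phi=\alpha+\beta$ with $\alpha\in\Omega^{1,0}(E)$ and $\beta\in\Omega^{0,1}(E)$. In a unitary coframe, $\alpha$ and $\beta$ are $2\times2$ matrices with columns $\alpha_a,\beta_a\in E$. Put
$$m=\alpha\alpha^*-\beta\beta^*,\qquad n=\alpha\alpha^*+\beta\beta^*,\qquad u=\tr n=|\phi|^2 .$$
If $\Lambda$ denotes contraction with $\omega$, then $i\Lambda Q=m$, and $Q^{2,0}$ has coefficient $\alpha_1\beta_2^*-\alpha_2\beta_1^*$. If $\zeta=0$ then $m=r$, so $\alpha$ is invertible and $\beta=0$. Thus in each fibre the zero set of $\zeta$ is the single $U(2)$-orbit
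$$\V_r=\{\beta=0,\ \alpha\alpha^*=r\}.$$
Let $\delta$ be the pointwise distance from $\phi$ to $\V_r$.

\begin{lemma}\label{alg}
Let $H_0=-i\Lambda\zeta=3r-m-\tr m$. Then pointwise
\begin{align}
\tfrac23u\tr H_0-\tr(H_0n)&\ge ru-C(r^2+|\zeta|^2),\label{alg1}\\
|\zeta|&\ge c\min(\sqrt r\,\delta,\ r).\label{alg2}
\end{align}
\end{lemma}

\begin{proof}
The left side of \eqref{alg1} equals $ru-\tr(m(u-n))$. Here $u-n\ge0$ is the adjugate of $n$, and $m\le n$, so $\tr(m(u-n))\le2\det n$. In a real orthonormal frame $n=\sum\phi_i\phi_i^*$, and hence
$$2\det n=2\sum_{i<j}|\phi_i\wedge\phi_j|^2\le\sum_{i<j}|\phi_i\phi_j^*-\phi_j\phi_i^*|_{HS}^2\le C|P|^2=2C|P^+|^2 .$$
This proves \eqref{alg1}.

For \eqref{alg2} we may take $r=1$ by scaling. The normal directions to $\V_1$ are given by $\dot\alpha=h\alpha$, with $h$ Hermitian, and by $\dot\beta$. The derivative of $(m,Q^{2,0})$ is injective on them. Moreover \eqref{alg1} shows that $|\zeta|$ is bounded below for large $u$. The claim follows by compactness.
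\end{proof}

Let $\nabla^c=\nabla-\frac12J(\nabla J)$ be the canonical connection, $A_0$ the induced connection on $T$, and $\phi_0$ the projection $TX\to T$ multiplied by $\sqrt r$. Then $\phi_0\in\V_r$. The form $d_{A_0}\phi_0$ is a multiple of the Nijenhuis tensor, so it has type $(0,2)$ and is self-dual. Also $d_{A_0}^*\phi_0=0$, because $d^*\omega=0$. Therefore $D_{A_0}\phi_0=0$.

To make $(A_0,\phi_0)$ an exact solution we add a bounded term to the first equation. Choose a smooth $U(2)$-equivariant bundle map $S\colon T^*X\otimes\C^2\to\Lambda^+\otimes\mathfrak u(2)$ with $S(\alpha)=\alpha F_{A_0}^+\alpha^{-1}$ on $\V_1$, and with compact support in the set where $\alpha$ is invertible. By equivariance, $S$ makes sense for any $E$. For $0\le\sigma\le1$ and $0\le t\le t_0$, consider
\begin{equation}\label{eqr}
F^++\zeta=\sigma S(\phi/\sqrt r),\qquad D_{A,t}\phi=0 .
\end{equation}

\begin{lemma}\label{gap}
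For large $r$, every solution of \eqref{eqr} on an admissible bundle with $\|\phi\|\le Mr$ satisfies $\|\phi\|^2+\|\zeta\|^2\le Cr$.
\end{lemma}

\begin{proof}
Put $H=i\Lambda F=H_0+O(1)$. Then $\int\tr H=2\pi c_1(T)\cdot[\omega]$ is a constant, and
\begin{equation}\label{split}
-2\langle F^+,P^+\rangle=-2\langle F^+,\zeta\rangle-r\tr H .
\end{equation}
The second equation gives $|D_A^*D_A\phi|\le C(|\nabla\phi|+|\phi|)$. So \eqref{weitz} implies
\begin{equation}\label{point}
r\tr H\ge\tfrac12d^*du+\tfrac12|\nabla\phi|^2+|\zeta|^2-C(1+u).
\end{equation}
Integrating, we obtain
\begin{equation}\label{first}
\|\nabla\phi\|^2+\|\zeta\|^2\le C(r+\|\phi\|^2).
\end{equation}

We now show that the set where $u$ is much larger than $r$ has small volume. Let $s=Kr$, where the constant $K$ will be chosen below, and let $\chi=\min(1,(s/u)^{1/8})$. Since $|du|^2\le4u|\nabla\phi|^2$, we have $\int\chi\,d^*du\ge-\frac12\int\chi|\nabla\phi|^2$. Thus \eqref{point} gives
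\begin{equation}\label{low}
\int\chi\tr H\ge\frac1{4r}\int\chi(|\nabla\phi|^2+|\zeta|^2)-\frac Cr\int\chi(1+u).
\end{equation}
On $\{u\ge s\}$, if $K$ and $r$ are large, \eqref{alg1} gives
$$\tr H\ge\frac{3\tr(Hn)}{2u}+r-\frac{C|\zeta|^2}u .$$
For a Lipschitz function $k$, Stokes' theorem applied to $k\langle\nabla\phi,\phi\rangle\wedge\omega$ shows that
$$\Big|\int k\tr(Hn)\Big|\le C\int|k|(|\nabla\phi|^2+u)+|dk||\phi||\nabla\phi| .$$
We take $k=(1-\chi)/u$, and note that $1/u\le\chi/s$ on its support. For large $r$ this yields
\begin{equation}\label{high}
\int(1-\chi)\tr H\ge\frac r2\int(1-\chi)-\frac C{Kr}\int\chi(|\nabla\phi|^2+|\zeta|^2),
\end{equation}
with $C$ independent of $K$. Fix $K\ge4C$ and add \eqref{low} to \eqref{high}. As $\chi u\le s^{1/8}u^{7/8}$ and $\|\phi\|\le Mr$, we get
$$r\int(1-\chi)\le C+Cr^{-7/8}\|\phi\|^{7/4}\le Cr^{7/8}.$$
Hence $\vol\{u\ge2s\}\le Cr^{-1/8}$. By the H\"older and Sobolev inequalities and \eqref{first},
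$$\|\phi\|^2\le Cr+Cr^{-1/16}\|\phi\|_{L^4}^2\le Cr+Cr^{-1/16}(r+\|\phi\|^2).$$
So $\|\phi\|^2\le Cr$ for large $r$, and \eqref{first} then bounds $\zeta$.
\end{proof}

\begin{lemma}\label{unique}
Let $\sigma=1$ and $t=0$, and let $r$ be large. Up to isomorphism, $(T,A_0,\phi_0)$ is the only solution of \eqref{eqr} on an admissible bundle with $\|\phi\|\le Mr$. The kernel of the linearized equations at this solution consists of infinitesimal gauge transformations.
\end{lemma}

\begin{proof}
Let $(A,\phi)$ be any pair on an admissible bundle, and put
$$\Psi=F^++\zeta-S(\phi/\sqrt r),\qquad \mathcal E=\|\nabla^c\phi\|^2+\|\zeta\|^2,$$
where $\nabla^c$ is now coupled to $A$. The tensor $N=\nabla-\nabla^c$ interchanges $\Lambda^{1,0}$ and $\Lambda^{0,1}$. The cross terms in $\|\nabla^c\phi+N\phi\|^2$ therefore pair $\nabla^c\alpha$ with $N\beta$ and $\nabla^c\beta$ with $N\alpha$. We integrate the latter by parts. Then \eqref{weitz} and \eqref{split} give an identity
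\begin{equation}\label{ident}
\|D_A\phi\|^2+2\int\langle\Psi,\zeta\rangle=\|\nabla^c\phi\|^2+2\|\zeta\|^2+\int b(\nabla^c\alpha,\beta)+r\int R(\phi/\sqrt r).
\end{equation}
Here $b$ is a fixed bilinear form. The function $R$ on $T^*X\otimes\C^2$ is the sum of a quadratic form, the term $-2\langle S,P^+-\eta_1\rangle$, and the term $-\tr(i\Lambda F_{A_0})$. It is smooth and $U(2)$-invariant, has at most quadratic growth, and does not depend on $r$, $E$ or $A$.

By invariance, $R$ restricts on $\V_1$ to a function $R_0$ on $X$. Apply \eqref{ident} to $(A_0,\phi_0+\epsilon\psi)$ for an arbitrary $\psi$. Every term other than the last is $O(\epsilon^2)$. It follows that $\int R_0=0$ and that the fibre derivative of $R$ vanishes along $\V_1$. Consequently $|r\int R(\phi/\sqrt r)|\le C\|\delta\|^2$. Since $|\beta|\le\delta$, we conclude from \eqref{ident} that
$$\mathcal E\le C(\|D_A\phi\|^2+\|\Psi\|^2+\|\delta\|^2).$$

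Suppose now that $\|\zeta\|^2\le Cr$. By \eqref{alg2}, the set $\{\delta\ge\sqrt r\}$ has volume at most $C/r$, and $\delta^2\le C|\zeta|^2/r$ outside it. Since $\nabla^c$ preserves $\V_r$, we have $|d\delta|\le|\nabla^c\phi|$. The Sobolev inequality gives
$$\|\delta\|^2\le Cr^{-1}\|\zeta\|^2+Cr^{-1/2}(\|\nabla^c\phi\|^2+\|\delta\|^2).$$
For large $r$ we therefore have
\begin{equation}\label{coercive}
\mathcal E\le C(\|D_A\phi\|^2+\|\Psi\|^2).
\end{equation}

By Lemma \ref{gap}, this applies to any solution with $\|\phi\|\le Mr$ and gives $\mathcal E=0$. Then $\beta=0$ and $\alpha/\sqrt r$ is a parallel unitary isomorphism $T\to E$, which proves the first assertion.

If $(a,\psi)$ solves the linearized equations, the right side of \eqref{coercive} is $O(\epsilon^4)$ at $(A_0+\epsilon a,\phi_0+\epsilon\psi)$. So the first variations of $\zeta$ and $\nabla^c\phi$ vanish. The vanishing of the first says that $\psi$ is tangent to $\V_r$, so we may assume $\psi=0$ after an infinitesimal gauge transformation. The vanishing of the second then gives $a=0$.
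\end{proof}

\subsection{Compactness and bubbling}

Let $\mathcal H$ be the space of imaginary self-dual harmonic forms, and let $\mathcal R\subset\mathcal H$ be the projection of $2\pi i\,H^2(X;\Q)$, a countable set. Fix a large $r$ with $\eta_r\notin\mathcal R$. From now on constants may depend on $r$.

We choose a smooth family of equations, parametrized by $\lambda\in[0,2]$, as follows. For $\lambda\le1$ we use \eqref{eqr}, with $(\sigma,t)$ moving from $(1,0)$ to $(0,t_0)$. For $\lambda\ge1$ we use \eqref{eq} with $t=t_0$, and let $\eta$ move in $\mathcal H\setminus\mathcal R$ from $\eta_r$ to a form with $\|\eta\|^2<\epsilon_0$, keeping $\|\eta\|\le\|\eta_r\|$. Such a path exists because $\dim\mathcal H\ge2$.

A solution on an admissible bundle is called {\bf bounded} if $\|\phi\|\le Mr$. By Lemmas \ref{witten} and \ref{gap}, no such solution has $\|\phi\|=Mr$. There is exactly one bounded solution at $\lambda=0$, and there is none at $\lambda=2$.

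The choice of path excludes two kinds of solutions:
\begin{itemize}
\item[(a)] those with $\phi=0$, since for them $\tr F^+=2\eta$;
\item[(b)] those with a parallel splitting $E=L_1\oplus L_2$ such that $\phi$ takes values in $L_1$, since for them $(2F_{L_2}-F_{L_1})^+=\eta$.
\end{itemize}
In both cases $S$ vanishes, and $\eta$ would lie in $\mathcal R$.

We want to achieve transversality with perturbations of order zero, and for this purpose we introduce auxiliary fields. Let $\D_A=d_A+d_A^*+i$, acting on $\Omega^*(E)$. It is invertible, and its inverse is compact and of norm at most $1$ on $L^2$. Given finitely many complex linear bundle maps $B_j\colon\Lambda^1_\C\to\Lambda^*_\C$, we add unknowns $s_j\in\Omega^*(E)$ and equations
$$\D_As_j=B_j\phi .$$
This changes neither the solution set nor the index.

We then add a term $\lambda(2-\lambda)\,\tau(\lambda,x,\phi(x),s(x))$ to the right side of the whole system. Here $\tau$ ranges over the Banach space of $U(2)$-equivariant bundle maps, with components in the targets of all the equations, which are bounded together with their derivatives up to some fixed large order.

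\begin{lemma}\label{compact}
Let $\tau_i\to\tau$, and take a bounded solution for each $\tau_i$, on a bundle $E_i$. After passing to a subsequence and changing gauge, the solutions converge in $C^1_{loc}$, outside a finite set $Z$, to a bounded solution for $\tau$ on a bundle $E$. The norms $\|\phi_i\|$ converge to $\|\phi\|$, and
$$c_2(E)=\lim c_2(E_i)-\sum_{x\in Z}k_x\quad\text{with all }k_x>0 .$$
\end{lemma}

\begin{proof}
We have $F^++P^+=O(1)$, so $-2\langle F^+,P^+\rangle\ge-C$. We also have $|D_A\phi|\le C(1+|\phi|)$. Multiply \eqref{weitz} by $(1+u)^p$ and integrate by parts on both sides. Moser iteration then bounds $\sup|\phi|$ in terms of $\|\phi\|$. Hence $F^+$ is uniformly bounded, and $\|F\|$ is bounded by \eqref{stokes}. The $s_j$ are bounded in $L^2$.

Let $Z$ be the finite set where $|F_i|^2$ concentrates. Uhlenbeck's theorem \cite{U1} and elliptic regularity give convergence outside $Z$. Since the limit has finite energy, in a uniformizing chart at $x\in Z$ it extends as an $L^2_1$ connection \cite{U2}. In a Coulomb gauge it lies in $L^p_1$ for all $p$, because $F^+$ is bounded. The fields $\phi$ and $s_j$ are in $L^2$, so they solve their equations weakly across $x$, and regularity follows. The local group preserves the connection, so its action extends over $x$.

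The convergence of $\|\phi_i\|$ follows from the uniform bound. As $F_i^+$ is bounded, only anti-self-dual curvature concentrates, and the last assertion follows from \eqref{stokes}.
\end{proof}

At the level of symbols, $D_A$ is the Dolbeault operator of $T^*\otimes E$, and $d_A^*+d_A^+$ on $\Omega^1(\mathfrak u(E))$ is the adjoint of the Dolbeault operator of $E^*\otimes E$. Writing $\chi$ for the index of a Dolbeault operator, we find that for fixed $\lambda$ the moduli space on $E$ has virtual dimension
$$\operatorname{ind}(E)=2\chi(T^*\otimes E)-2\chi(E^*\otimes E).$$
Thus $\operatorname{ind}(T)=0$. At a singular point, bubbling can carry off a small fraction of an instanton and can change the isotropy representation. The next lemma shows that the dimension drops nevertheless. The representation $W$ in its proof is the one that appears in the equivariant ADHM construction (cf. \cite{KN}).

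\begin{lemma}\label{index}
If in Lemma \ref{compact} all $E_i=T$ and $Z\neq\emptyset$, then $\operatorname{ind}(E)\le-2$.
\end{lemma}

\begin{proof}
Let $x\in Z$ have local group $\Gamma$, possibly trivial. Restrict $A_i$ to a small ball in the chart at $x$. Near its boundary $A_i$ is close to the limit connection, so it can be cut off there to the flat connection with fibre $E_x$. We obtain a $\Gamma$-invariant connection over $S^4$, on a bundle with $c_2=|\Gamma|k_x$ whose fibres at $0$ and $\infty$ are $T_x$ and $E_x$.

The self-dual curvature of this connection is arbitrarily small in $L^2$ if the ball is small and $i$ is large. By the Lichnerowicz formula and the Sobolev inequality, the coupled Dirac operator has no kernel on positive spinors. Its equivariant index is thus $-W$ for an honest representation $W=W_x$ of $\Gamma$. The index theorem gives $\dim W=|\Gamma|k_x>0$. For $\gamma\ne1$ the fixed points are $0$ and $\infty$, and the Lefschetz formula gives
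\begin{equation}\label{char}
\tr(\gamma|E_x)-\tr(\gamma|T_x)=(2-\tr(\gamma|T_x))\tr(\gamma|W).
\end{equation}
This holds trivially for $\gamma=1$ as well.

The virtual bundle $E-T$ has rank $0$, real first Chern class $0$, and $ch_2=\sum k_x$. Let $(\,,\,)$ be the inner product of characters. Kawasaki's index formula \cite{K} and \eqref{char} give
$$-\tfrac12\operatorname{ind}(E)=\chi\big((E-T)^*\otimes E\big)=\sum_{x\in Z}(W_x,E_x).$$
By \eqref{char} again,
$$(W,E_x)=(W,T_x)+\frac1{|\Gamma|}\sum_{\gamma}(2-\tr(\gamma|T_x))\,|\tr(\gamma|W)|^2 .$$
Both terms are nonnegative. If the second vanishes, then $W$ is a positive multiple of the regular representation, and the first is positive. So each $(W_x,E_x)$ is a positive integer.
\end{proof}

\subsection{Transversality and the proof of Theorem \ref{bmy}}

We say that a solution is {\bf spanning} if the components of $\phi$ and the $s_j$ together span $E_x$ at some nonsingular point $x$.

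\begin{lemma}\label{span}
The maps $B_j$ can be chosen so that, for all small $\tau$, every bounded solution is spanning and has $\|\phi\|<Mr$.
\end{lemma}

\begin{proof}
By Lemma \ref{compact} it suffices to treat $\tau=0$. Take a dense sequence of maps $B_j$ and suppose that no initial segment of it works. Lemma \ref{compact} and a diagonal argument give a solution $(A,\phi)$ such that, for every $B$, the components of $\phi$ and $\D_A^{-1}B\phi$ nowhere span $E$. By (a), $\phi$ is not identically zero. Let $U$ be the set of nonsingular points where $\phi\ne0$. Over $U$, the components of $\phi$ span a line bundle $L$, and every $\D_A^{-1}B\phi$ takes values in $L$.

Let $h\in\Omega^1(\operatorname{Hom}(L,L^\perp))$ be the second fundamental form. For an $L$-valued form $\xi$, the $L^\perp$-component of $\D_A\xi$ is the Clifford product $h\cdot\xi$. Let $\xi$ be a section of $L$ supported in a coordinate ball in $U$, and let $\xi_k=e^{ikx_1}\xi$. The $L$-component of $\D_A\xi_k$ equals $B\phi$ for some $B$. Therefore
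$$\xi_k'=\xi_k-\D_A^{-1}(h\cdot\xi_k)=\D_A^{-1}B\phi$$
takes values in $L$ over $U$. So does $\D_A\xi_k'$, and hence $h\cdot\xi_k'=0$. Since $\xi_k\to0$ weakly and $\D_A^{-1}$ is compact, $\|\xi_k'-\xi_k\|\to0$. It follows that $h\cdot\xi=0$. Thus $h=0$, and $L$ is parallel.

By B\"ar's theorem \cite{B}, the zero set of a nontrivial solution of a Dirac equation on a connected $4$-manifold has Hausdorff dimension at most $2$. The orthogonal projection onto $L$ is bounded and is parallel outside such a set, so it extends to a parallel projection on $X$. This contradicts (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{bmy}]
Fix $B_j$ as in Lemma \ref{span}, and consider a bounded solution with $0<\lambda<2$ and $\tau$ small. On a nonempty open set, $U(2)$ acts freely on the values of $(\phi,s)$. So the solution has trivial stabilizer, and by varying $\tau$ we can produce any variation of the right side supported in this set. An element of the cokernel of the universal linearization must vanish there. It solves the adjoint of the gauge-fixed linearized system, which is of Dirac type, so it vanishes everywhere by unique continuation \cite{Ar}.

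There are countably many admissible bundles. By the Sard--Smale theorem we may choose a small $\tau$ for which the parametrized moduli space of bounded solutions over $0<\lambda<2$ is regular, of dimension $\operatorname{ind}(E)+1$, for every $E$ with $\operatorname{ind}(E)\le0$. The equations at $\lambda=0$ and $\lambda=2$ are unperturbed. Hence there is no bounded solution with $\operatorname{ind}(E)\le-2$ for any $\lambda\in[0,2]$.

By Lemmas \ref{compact} and \ref{index}, the parametrized moduli space for $E=T$ is compact. By Lemmas \ref{unique} and \ref{span}, it is a $1$-manifold with exactly one boundary point. This is impossible.
\end{proof}

\section{The orbifold associated to a symplectic curve}

Let $\Sigma$ be a symplectic curve of even degree $d\ge4$ with simple singularities. Its double cover is an orbifold with rational double points, but we do not know whether it has a Morse function as in Theorem \ref{bmy}. We will obtain one by a fibre sum, which changes the Chern numbers by only $O(d)$.

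\subsection{The double cover and its fibration}

Choose a tame almost complex structure $J$ for which $\Sigma$ is holomorphic and which is the given complex structure near the singular points. We may assume that $J$ is integrable near all of $\Sigma$. Indeed, along the smooth part one can use a holomorphic structure on the normal bundle. The resulting complex structure agrees with $J$ at the points of $\Sigma$, so it is tame nearby, and tame structures extend.

Let $Y$ be the blow-up at a generic point outside $\Sigma$, near which we also take $J$ to be integrable. Then $J$ lifts to $Y$ and is tamed by a symplectic form $\omega_Y$. The $J$-lines through the point give a smooth sphere bundle $\pi\colon Y\to S^2$ \cite{Gr}. Its fibres are transverse to $\Sigma$ except at finitely many points, which are singular points or tangencies (cf. \cite{KK}).

We modify $\pi$ near each of these points $q$. Take holomorphic coordinates $(x,y)$ centered at $q$ in which the fibre is $\{x=0\}$, and fix a coordinate on the base centered at $\pi(q)$. Then $\pi=G(x,y)\,x$, where $G$ takes values in $GL^+_2(\mathbb R)$. In a tiny ball we replace $G$ by a function which is the identity near $q$, stays in a fixed compact set, and satisfies $|dG|\le\epsilon/|(x,y)|$. For small $\epsilon$ the new map is still a submersion. Along a branch $(x(t),y(t))$ of $\Sigma$ its derivative is $Gx'(t)+O(\epsilon|x'(t)|)$, so no new tangencies appear. Thus we may assume that $\pi=x$ near $q$.

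Let $\varpi\colon X_0\to Y$ be the double cover branched along $\Sigma$. It is an almost complex orbifold with one singular point $\C^2/\Gamma_p$ for each singular point $p$ of $\Sigma$. The map $\Pi=\pi\circ\varpi$ is a submersion except at finitely many points. Near each of them it is the function $x$ on a surface $z^2=h(x,y)$. A regular fibre $F$ away from the modifications is a pseudoholomorphic curve of genus $g=d/2-1\ge1$.

\begin{lemma}
The almost complex structure of $X_0$ is tamed by an orbifold symplectic form.
\end{lemma}

\begin{proof}
We have $\varpi^*\omega_Y(v,Jv)\ge0$, with equality only on $\ker d\varpi$. Let $\psi_0$ be the squared norm of the section $z$ defining the ramification curve, cut off outside the region where $J$ is integrable. Along this curve $i\partial\bar\partial\psi_0$ is semipositive, and at nonsingular points it is positive on $\ker d\varpi$. Let $\psi_1$ be supported near the singular points and equal to $|w|^2$ in a uniformizing coordinate $w$ close to each of them. For small $\epsilon'>0$, the form $i\partial\bar\partial(\psi_0+\epsilon'\psi_1)$ is positive on all of $\ker d\varpi$. We add a small positive multiple of it to $\varpi^*\omega_Y$.
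\end{proof}

\subsection{Cancelling the one-handles}

Let $X_1=\CP^2\#(4g+5)\overline{\CP}{}^2$, with its hyperelliptic Lefschetz fibration of genus $g$. Its vanishing cycles include a chain $a_1,\dots,a_{2g}$ (see \cite[Chapter 8]{GS}). Let $X$ be the symplectic sum \cite{Go} of $X_0$ and $X_1$ along regular fibres.

\begin{lemma}\label{handles}
The orbifold $X$ has a Morse function with no critical point of index $1$.
\end{lemma}

\begin{proof}
The complement of a fibre in $X_1$ is $F\times D^2$ with $2$-handles attached along the vanishing cycles. A neighborhood of the chain in $F$ is the complement of a disc. Hence $F\times D^2$ has a handle decomposition with one $0$-handle, $2g$ one-handles and one $2$-handle, in which $a_i$ runs once over the $i$-th one-handle and over no other. So all the one-handles cancel.

We now attach the complement of a fibre in $X_0$, by enlarging a region in the base across one critical value at a time. At each critical point a Milnor neighborhood is attached. This is a cone on $S^3/\Gamma$, where $\Gamma$ is trivial at a tangency. It is attached along $\Phi\times[0,1]\subset S^3/\Gamma$, where $\Phi$ is a page of the Milnor open book of the function $x$. The rest of $S^3/\Gamma$ is the other half of the open book, a handlebody. So $S^3/\Gamma$ is obtained from $\Phi\times[0,1]$ by handles of index $2$ and $3$. Attaching the Milnor neighborhood therefore amounts to attaching $4$-dimensional handles of index $2$ and $3$, followed by a smaller cone glued along its whole boundary. On that cone we use a constant minus $|w|^2$, which has a critical point of index $4$.

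Finally we attach $F\times D^2$ along $F\times S^1$. This uses handles of index $2$, $3$ and $4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
First let $d\ge4$ be even. The adjunction formula gives $e(\Sigma)=3d-d^2+\sum\mu_p$. We have $e(X_0)=8-e(\Sigma)$ and $K_{X_0}=\varpi^*(K_Y+\frac12\Sigma)$. Hence
$$c_2(X_0)=d^2-3d+8-\sum m(p),\qquad c_1^2(X_0)=\tfrac12d^2-6d+16 .$$
For $X_1$ we have $c_2=4g+8$ and $c_1^2=4-4g$. The symplectic sum adds a further $4(g-1)$ to $c_2$ and $8(g-1)$ to $c_1^2$. Thus
$$c_2(X)=d^2+d+4-\sum m(p),\qquad c_1^2(X)=\tfrac12d^2-4d+8 .$$
The minimal resolution of $X$ is almost complex, with the same $c_1^2$ and $b_2^+$, and with Euler number $d^2+d+4$. It is simply connected by the proof of Lemma \ref{handles}. Noether's formula gives $b_2^+(X)=1+d(d-2)/4\ge3$. So Theorem \ref{bmy} applies, and
\begin{equation}\label{even}
3\sum m(p)\le\tfrac52d^2+7d+4\le\tfrac52(d+2)^2 .
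\end{equation}

If $d\ge3$ is odd, we add to $\Sigma$ a transverse $J$-line, which creates $d$ nodes. The first inequality in \eqref{even} then gives $3\sum m(p)\le\frac52d^2+\frac{15}2d+\frac{27}2$, and this is at most $\frac52(d+2)^2$. For $d\le2$ the theorem is trivial.
\end{proof}

\section{From the Bolza curve to plane curves with many tacnodes}

\subsection{Nine mutually tangent curves}

Let $B$ be the Bolza curve $y^2=x^5-x$, of genus two. Its Jacobian is known to give rise to orbifold ball quotients (see \cite{De,KRR}), which is where one expects equality in the BMY inequality. We need the following configuration on it.

\begin{lemma}\label{bolza}
The Jacobian of $B$ contains a curve $\Delta$, a union of nine translates of $B$, with $\Delta^2=162$, whose singularities are exactly $36$ tacnodes.
\end{lemma}

\begin{proof}
The group $\operatorname{Aut}(B)=GL_2(\mathbb F_3)$ contains a quaternion group $\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}$, in which $-1$ is the hyperelliptic involution. It also contains an element $\rho$ of order three which permutes $\mathbf i,\mathbf j,\mathbf k$ cyclically by conjugation. The quotient $B/\rho$ is a sphere, so $1+\rho+\rho^2=0$ on $\operatorname{Pic}^0(B)$.

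Let $p$ be a fixed point of $\rho$. It is not a Weierstrass point, since those have stabilizers of order $8$. The class $x=2p-K_B$ is fixed by $\rho$, so $3x=0$. Applying $1+\rho+\rho^2$ to $\mathbf ix$ gives $\mathbf ix+\mathbf jx+\mathbf kx=0$, and applying $\mathbf i$ to this gives $x=\mathbf kx-\mathbf jx$. So with $a=\mathbf ix$ and $b=\mathbf jx$, the orbit of $x$ under the quaternion group is
$$\{\pm a,\ \pm b,\ \pm(a+b),\ \pm(a-b)\}.$$
The orbit of $p$ has eight points, and $p'\mapsto2p'-K_B$ is injective away from the Weierstrass points. Hence these eight classes are the nonzero elements of a subgroup $H$ of order nine.

Embed $B$ in $\operatorname{Pic}^1(B)$ and let $\Delta=\bigcup_{y\in H}(B+y)$. As $B^2=2$, we have $\Delta^2=162$. Let $y=2p'-K_B$ be a nonzero element of $H$. A point of $B$ lies on $B+y$ exactly when it occurs in an effective divisor of class $K_B+y$, and the only such divisor is $2p'$. So $B$ and $B+y$ meet only at $p'$, with multiplicity two. Different $y$ give different points, so no three components of $\Delta$ meet. Thus the singularities of $\Delta$ are $\binom92=36$ tacnodes.
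\end{proof}

\subsection{Transplanting the configuration}

Normalize $\omega=\omega_{FS}$ so that $\int\omega^2=1$, and let $L$ be the Hermitian line bundle with Chern form $\omega$. Given a compatible almost complex structure, we measure derivatives of sections of $L^d$ in the metric $g_d$ associated to $d\cdot\omega$. A sequence of sections $s_d$ is {\bf asymptotically holomorphic} if it is bounded in $C^2$ and $\bar\partial s_d$ is $O(d^{-1/2})$ in $C^1$. It is {\bf uniformly transverse} on a set if $|s_d|+|\partial s_d|$ is bounded below there, independently of $d$. On such a set the zero locus is a symplectic surface for large $d$.

We use Donaldson's theorem \cite{Do} in the form given by Auroux \cite{Au}: an asymptotically holomorphic sequence can be made uniformly transverse, for large $d$, by adding an asymptotically holomorphic sequence of arbitrarily small $C^1$-norm. The perturbation is a sum of sections supported in balls whose radii in the original metric tend to zero. So to obtain transversality on a compact set, one can take the perturbation to be supported in any given neighborhood of that set.

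\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{upper} gives $\limsup t(d)/d^2\le\frac29$. For the lower bound fix $\epsilon>0$. The complement of a line in $\CP^2$ is a standard symplectic ball. Choose relatively compact concentric balls $U_1\Subset U_2\Subset U_3\Subset U_4$ in it with $\int_{U_1}\omega^2>1-\epsilon$. Choose a compatible almost complex structure on $\CP^2$ which is the flat one on $U_4$.

Let $\theta$ be the section of $\mathcal O(\Delta)$ defining the curve of Lemma \ref{bolza}. This bundle is base point free, so it has a section $\theta'$ which vanishes at no tacnode. Fix small disjoint balls around the tacnodes. There is a $c_0>0$ with the following two properties. Outside the balls, the sections $\theta+c\theta'$ with $0\le c\le c_0$ are transverse to zero, uniformly in $c$. Inside the balls, their zero loci are smooth for $0<c\le c_0$.

Give $\mathcal O(\Delta)$ a metric with translation invariant Chern form. Pull it back to the universal cover $\C^2$, and take complex linear coordinates in which this form is standard. Then $(U_4,d\cdot\omega)$ is identified with a large ball in $\C^2$. The pulled back bundle is identified with $L^d$, since the two have the same curvature. We regard $\theta$ and $\theta'$ as holomorphic sections of $L^d$ over $U_4$. By periodicity, they are bounded with all derivatives, uniformly in $d$.

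Choose functions $\chi_d\colon U_4\to[0,c_0]$ which vanish on $U_1$, equal $c_0$ outside $U_2$, are constant on each of the small balls around the tacnodes, and have derivatives of size $O(d^{-1/2})$. To obtain them, compose a fixed cutoff function with a smooth map of $\C^2$ which commutes with the lattice and collapses each small ball to its center. Let $\psi$ be a fixed cutoff function which equals $1$ on $U_3$ and is supported in $U_4$. Then
$$s_d=\psi\,(\theta+\chi_d\theta')$$
is an asymptotically holomorphic sequence on $\CP^2$. It is uniformly transverse on $U_3\setminus U_2$, and also on $U_3$ outside the small balls. On the small balls in $U_3$ it is holomorphic. There its zero locus has a tacnode if $\chi_d=0$ and is smooth otherwise.

Take a ball $U'$ with $U_2\Subset U'\Subset U_3$. By Donaldson's theorem we can make $s_d$ uniformly transverse outside $U'$. We take the perturbation to vanish near $\overline{U_2}$ and to be so small that transversality on $U_3\setminus U_2$ is preserved. For all large $d$, the zero locus is then a symplectic curve of degree $d$ whose only singularities are tacnodes. These include all the tacnodes of $\{\theta=0\}$ in $U_1$.

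A fundamental domain of the lattice contains $36$ tacnodes, and the square of the Chern form has integral $162$ over it. The number of tacnodes in $U_1$ is therefore
$$\Big(\frac{36}{162}+o(1)\Big)\,d^2\int_{U_1}\omega^2\ \ge\ \Big(\frac29(1-\epsilon)+o(1)\Big)d^2 .$$
Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
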